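\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\ii}{\mathfrak i}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
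\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Optimal error terms for supercuspidal families]{Optimal error terms in Sato--Tate equidistribution for supercuspidal families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E35, 22E50, 11F72}

\begin{abstract}
Kim, Shin and Templier proved a Sato--Tate theorem with a power saving for automorphic representations having prescribed tame supercuspidal components at a fixed set $S$ of large primes. For absolutely simple adjoint groups we prove it for all supercuspidals, in every residue characteristic, with an explicit exponent that is best possible whenever the group is split. We also let $S$ vary. There is always a power saving uniform in $S$. For regular supercuspidals the optimal exponent persists, except in type $A_1$, where it drops from $1$ to $3/4$. The main tool is a resolution of an arbitrary discrete series representation by $K$-types of nearly minimal dimension.
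\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Limit multiplicity}
Let $G$ be an absolutely simple adjoint group over a totally real field $F$, of dimension $n$ and rank $r$, with absolute root system $\Phi$ and Weyl group $W$. Assume that $G(F_\infty)$ has a compact maximal torus. At each finite place where $G$ is unramified fix a hyperspecial subgroup $K_v$, almost all coming from one integral model. Fix local Haar measures, with $\vol(K_v)=1$. Fix also a finite set $S_0$ of finite places and a compact open subgroup $K_{S_0}\subset G(F_{S_0})$. The following data will vary:
\begin{itemize}
\item a nonempty finite set $S$ of finite places, disjoint from $S_0$, such that $G$ is unramified outside $\fS:=S_\infty\cup S_0\cup S$;
\item an irreducible algebraic representation $\xi$ of $G(F_\infty)$ with regular highest weight, which determines a discrete series $L$-packet $\Pi_\infty(\xi)$;
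\item an irreducible representation $\sigma=\otimes_{v\in S}\sigma_v$, each $\sigma_v$ being supercuspidal or Steinberg.
\end{itemize}
Let $\cF=\cF(\xi,\sigma,K_{S_0})$ be the multi-set of discrete automorphic representations $\pi$ with $\pi_\infty\in\Pi_\infty(\xi)$ and $\pi_S\simeq\sigma$ that are $K_v$-spherical for $v\notin\fS$. Each $\pi$ is counted $m_{\rm disc}(\pi)\dim\pi_{S_0}^{K_{S_0}}$ times. Put
\[
M:=\dim(\xi)\deg(\sigma),\qquad q_S:=\prod_{v\in S}q_v ,
\]
where $\deg$ is the formal degree.

Kim, Shin and Templier \cite[Thms.~1.2 and 5.4]{KST} studied these families for supercuspidal $\sigma$. They obtained $|\cF|\sim cM$, and equidistribution of Hecke eigenvalues with a power saving, when $S$ is fixed and consists of places of large residue characteristic, and $\xi$ stays in a cone away from the walls. Their local estimate saves $\deg(\sigma)^{\eta}$ for any $\eta<1/n$. In \cite[\S3.5]{KST} they ask for a version in which $S$ and $\sigma$ vary together. We determine the true exponent, remove the restrictions on $S$ and the cone condition, and answer this question for supercuspidal and Steinberg components.

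\subsection{Equidistribution with the optimal exponent}
For a maximal torus $T$ of $G$ over $\mathbb C$, define
\begin{equation}\label{e:nu}
\nu:=\min_{\substack{1\ne\gamma\in T(\mathbb C)\\ 0\neq\lambda\in X_*(T)}}
\frac{\#\{\alpha\in\Phi:\ \alpha(\gamma)\neq1,\ \langle\alpha,\lambda\rangle\neq0\}}{\#\{\alpha\in\Phi:\ \langle\alpha,\lambda\rangle\ne0\}} .
\end{equation}
This exponent governs the size of characters of compact Lie groups, and its values are known from that setting \cite{HWY,HY}. The last row below is the least dimension of a nontrivial semisimple conjugacy class.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccccccccc}
\Phi&A_r&B_{r\ge2}&C_3&C_{r\ge4}&D_{r\ge4}&E_6&E_7&E_8&F_4&G_2\\ \hline
\nu&\frac1r&\frac1{2r-1}&\frac13&\frac2{2r-1}&\frac1{r-1}&\frac38&\frac4{11}&\frac8{19}&\frac4{15}&\frac25\\
\dim&2r&2r&8&4r-4&4r-4&32&54&112&16&6
\end{array}
\]
We use the table only through the following inequalities, in which $I_\gamma$ is the connected centralizer of a semisimple element $\gamma\neq1$:
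\begin{equation}\label{e:table}
\nu\ge 1/n,\qquad \dim I_\gamma\le n-2r,\qquad \dim I_\gamma\le(1-\nu)n\ \text{ if }\Phi\ne A_1 .
\end{equation}

\begin{thm}\label{t:main}
There are constants $c,A>0$ with the following property. Let $S,\xi,\sigma$ be as above, let $\phi$ be the characteristic function of a double coset of $\prod_{v\notin\fS}K_v$ in $G(\A_F^\fS)$, and put
\[
\cE:=\sum_{\pi\in\cF}\tr\pi^\fS(\phi)-cM\phi(1).
\]
Then, for every $\epsilon>0$:
\begin{enumerate}[\rm(i)]
\item $\cE\ll q_S^{\nu n/2}M^{1-\nu}\|\phi\|_1^A$;
\item $\cE\ll_\epsilon M^{1-1/n+\epsilon}\|\phi\|_1^A$;
\item if every $\sigma_v$ is a regular supercuspidal in the sense of \cite{Kal}, then
\[
\cE\ll_\epsilon M^{1-\nu+\epsilon}\|\phi\|_1^A\quad(\Phi\neq A_1),\qquad
\cE\ll_\epsilon M^{1/4+\epsilon}\|\phi\|_1^A\quad(\Phi=A_1).
\]
\end{enumerate}
All constants are independent of $S$, $\xi$, $\sigma$ and $\phi$. In {\rm(iii)} the hypothesis may be dropped at any fixed finite set of places.
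\end{thm}

For fixed $S$, part (i) gives $|\cF|=cM+O(M^{1-\nu})$. Hence
\[
\sum_{\pi\in\cF}\tr\pi^\fS(\phi)=|\cF|\,\phi(1)+O\bigl(|\cF|^{1-\nu}\|\phi\|_1^A\bigr),
\]
which is the form used in \cite{KST}. For $E_8$, for instance, the saving in the depth aspect improves from $1/248$ to $8/19$. The exponent in Theorem \ref{t:main}(i) cannot be improved, even when the weight is fixed.

\begin{thm}\label{t:sharp}
Suppose that $G$ is split. There exist $S_0$, $K_{S_0}$, $\xi$, a place $v$, and a sequence of regular supercuspidals $\sigma$ of $G(F_v)$ with $\deg(\sigma)\to\infty$, along which
$\bigl||\cF|-cM\bigr|\gg M^{1-\nu}$.
\end{thm}

\begin{ex}\label{ex:PGL2}
Take $G=\PGL(2)$ over $\Q$ and $S_0=\emptyset$. Here $\nu=1$, so for fixed $S$ and $\phi$ the error is bounded; compare \cite{Wei,Kni}. Now fix the weight and let $S=\{p\}$ vary. There are $2(p-1)$ supercuspidals of conductor $p^3$. They have the same formal degree, of size $p^2$, and half of them have each root number. By \cite[Thm.~1.1]{PQ}, the numbers of newforms of level $p^3$ with the two signs differ by $\gg p\,h(-p)$, where $h(-p)$ is the class number of $\Q(\sqrt{-p})$. So for some $\sigma$ we have $\bigl||\cF|-cM\bigr|\gg h(-p)\gg_\epsilon M^{1/4-\epsilon}$. Thus the exponent $\nu$ is \emph{not} uniform in $S$ in type $A_1$, and the exponent $1/4$ in (iii) is optimal.
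\end{ex}

\subsection{Orbital integrals of discrete series}
The local result behind (i) is Theorem \ref{t:local}. It states that
\begin{equation}\label{e:introlocal}
|O_\gamma(f_\pi)|\le (q_v/D(\gamma))^{O(1)}\deg(\pi)^{1-\nu}
\end{equation}
for every finite place $v$, every discrete series representation $\pi$ of $G(F_v)$ with pseudo-coefficient $f_\pi$, and every elliptic $\gamma\neq1$. The bound of \cite[Thm.~3.11]{KST} rests on Yu's construction. For regular $\gamma$ and compactly induced $\pi$, Szumowicz \cite{Szu}, building on an estimate of Fr\k{a}czyk, gave a bound independent of $\pi$. The trace formula also involves singular $\gamma$, and these determine the exponent.

Our proof of \eqref{e:introlocal} uses no classification. Howe's Kirillov theory \cite{How77} attaches subsets of the Lie algebra to the $K$-types of $\pi$. We minimize over these a function that is convex on the building. The depth of Moy and Prasad \cite{MP} measures only the norm of $\ad Y$, whereas our function sees all its exterior powers. This forces a minimizer to be diagonal up to a bounded error. The minimizers form a coefficient system that resolves $\pi$, in the manner of Schneider--Stuhler \cite{SS} and Meyer--Solleveld \cite{MS}. Divisibility by powers of $p$ then gives the size of $\deg(\pi)$, and a linearization of commutators bounds the traces of $\gamma$.

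The power of $q_v$ in \eqref{e:introlocal} is harmless at the places dividing the discriminant of $\gamma$. At the other places of $S$ we compute with Yu's construction (Section \ref{s:large}). The global argument in Section \ref{s:global} follows the scheme of \cite{ST,KST}, but it has to allow for centralizers that ramify inside the varying set $S$. These produce the class numbers of Example \ref{ex:PGL2}, and those found in \cite{Mar} for Steinberg components. The estimate at the infinite places is that of \cite{HWY,HY}.

\subsection{Remaining questions}
We do not know whether (iii) holds for supercuspidals that are not regular; for them we have only (i) and (ii). The dependence on $\gamma$ in \eqref{e:introlocal} is cruder than the factor $D(\gamma)^{-1/2}$ of \cite{KST}, which globally affects only $A$. Finally, for fixed $S$ the proof of (i) applies to every discrete series $\sigma$, but then each $\pi$ must be weighted by $\tr\pi_S(f_\sigma)$, which can be nonzero for nontempered $\pi_S$.

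\subsection{Notation}
Constants implied by $O$, $\ll$ and $\asymp$ depend only on the data fixed above, and not on the place under consideration. At a place with residue field $\F_q$, we write $a\lesssim a'$ for $a\le q^{O(1)}a'$, and $a\lesssim_\gamma a'$ for $a\le(q/D(\gamma))^{O(1)}a'$. The latter is used only when $\gamma$ lies in a compact subgroup, so that $D(\gamma)\le1$. Constants arising from finitely many places are absorbed by these conventions. We abbreviate $\Ad(g)Y$ to $gY$.

\section{Norms and the orbit method}

\subsection{Notation and definitions}
Until the end of Section \ref{s:large}, $k=F_v$ is a non-archimedean completion, with integers $\cO$, uniformizer $\varpi$, residue characteristic $p$, and $|\varpi|=q^{-1}$. Put $\g=\Lie G(k)$. Let $\langle\,,\rangle$ be the Killing form and $\psi$ the local component of the standard character of $\A_F/F$. The dual of a lattice $L$ under $\psi(\langle\,,\rangle)$ is $L^\perp$. For semisimple $\gamma\in G(k)$ write
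\[
I=I_\gamma,\qquad \ii=\Lie I(k),\qquad \m=(1-\gamma)\g,\qquad D(\gamma)=|\det(1-\gamma|\m)| .
\]
Nondegenerate subspaces of $\g$ carry their self-dual measures, which we transfer to $G(k)$ and $I(k)$ by the exponential map. This defines the orbital integral $O_\gamma$ over $I(k)\backslash G(k)$. It changes the formal degrees of the introduction by factors whose product over any set of places is $\asymp1$.

Choose a Galois extension $E/k$ that splits all maximal $k$-tori of $G$. We may take $[E:k]=O(1)$, with $E/k$ tame for almost all $v$. Let $e_E$ be its ramification index, let $\cB_E$ be the building of $G(E)$, and put $\cX:=\cB_E^{\Gal(E/k)}$. This is a closed convex subset of a CAT(0) space, and it meets the apartment over $E$ of every maximal $k$-torus. Fix $o\in\cX$, equal to the vertex of $K_v$ when $G$ is unramified at $v$. The stabilizer of $x$ in $G(k)$ is $G_x$.

Each $x\in\cB_E$ has a Moy--Prasad norm $\|\cdot\|_x$ on $\g_E$, which determines $x$. If $x$ lies in the apartment of $T$, and $x_0$ is a special vertex there, then a Chevalley basis for $x_0$ is orthogonal. Its vectors in $X_*(T)$ have norm $1$, and the root vector for $\alpha$ has norm $q^{-\alpha(x-x_0)}$. We have $\|[Y,Z]\|_x\le\|Y\|_x\|Z\|_x$, and $\|\cdot\|_y\le q^{d(x,y)}\|\cdot\|_x$ for the metric $d(x,y)^2=\sum_\alpha\alpha(x-y)^2$. Let $\g_{x,t}$ be the ball of radius $q^{-t}$ in $\g$. The unit ball of a nondegenerate subspace is contained in its dual, so it has volume at most $1$.

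\begin{lem}\label{l:cocompact}
There is a closed ball $\cC\subset\cX$ about $o$, of radius $O(1)$, with $G(k)\cC=\cX$.
\end{lem}
\begin{proof}
For almost all $v$, the space $\cX$ is the building of the unramified group $G(k)$, and the claim is clear. So fix $v$. After translating $x\in\cX$, the group $G_x$ lies in one of finitely many maximal compact subgroups. It contains $\exp(p^2\g_{x,0})$, so $\g_{x,0}$ lies in a fixed lattice. The unit ball of $\|\cdot\|_x$ in $\g_E$ is Galois stable, hence contained in $\g_{x,0}$ times the inverse different of $E/k$. Thus $\|\cdot\|_o\ll\|\cdot\|_x$, which bounds $d(o,x)$.
\end{proof}

\subsection{Two elementary estimates}
For $Y$ in the Lie algebra over $\bar k$ or $\mathbb C$, let $\Delta(Y):=\prod\max(1,|z|)$, the product being over the eigenvalues $z$ of $\ad Y$.

\begin{lem}\label{l:roots}
Let $T$ be a maximal torus, $1\neq\gamma\in T$ and $H\in\Lie T$. Then
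\[
\prod_{\alpha(\gamma)\neq1}\max(1,|\alpha(H)|)\gg\Delta(H)^\nu .
\]
\end{lem}
\begin{proof}
Let $\Psi_t$ be the set of roots in the $\Q$-span of $\{\alpha:|\alpha(H)|\le t\}$. It is the set of roots orthogonal to some cocharacter, and $|\alpha(H)|\le Ct$ on it, with $C=O(1)$. By \eqref{e:nu},
\[
\#\{\alpha:\alpha(\gamma)\ne1,\ |\alpha(H)|>t\}\ge\nu\,|\Phi\setminus\Psi_t|\ge\nu\,\#\{\alpha:|\alpha(H)|>Ct\}.
\]
Integrate against $dt/t$ over $t\ge1$.
\end{proof}

\begin{lem}\label{l:orbital}
For semisimple $\gamma$ and $t\ge1$, the orbital integral at $\gamma$ of the characteristic function of $\{g:\|\Ad g\|_o\le t\}$ is at most $(qt)^{O(1)}D(\gamma)^{-1}$.
\end{lem}
\begin{proof}
View the class of $\gamma$ in $\mathrm{End}(\g)=k^{n^2}$, using a basis of $\g_{o,0}$. It lies in a smooth variety of dimension $a=\dim\m$ and degree $O(1)$, and the orbit map from $I(k)\backslash G(k)$ has fibres of size $O(1)$. Consider a point of norm at most $t$, which we may call $\gamma$. The tangent map there is $Z\mapsto\ad((1-\gamma)Z)\Ad\gamma$ on $\m$. Since $\|\Ad\gamma^{-1}\|_o\le t^n$, the preimage of the unit ball has volume at most $(qt)^{O(1)}D(\gamma)^{-1}$. Some coordinate projection to $k^a$ is an isometry on the tangent space. So the invariant measure is at most $(qt)^{O(1)}D(\gamma)^{-1}$ times the sum of the pull-backs of Haar measure under all coordinate projections. Where such a projection is \'etale, its fibres have $O(1)$ points by B\'ezout's theorem, and the image of our set has volume $\lesssim t^a$.
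\end{proof}

\subsection{Idempotents}
Call a lattice $L\subset\g$ \emph{small} if $[L,L]\subset p^2L$. Then $\exp$ is a measure-preserving bijection from $L$ onto an open pro-$p$ subgroup. A compact subset $\Omega\subset\g$ is \emph{$L$-admissible} if it is stable under $\exp L$ and under translation by $(pL)^\perp$. For such a set define a function on $G(k)$, supported in $\exp(pL)$, by
\[
e_\Omega(\exp Z):=\int_\Omega\psi(-\langle Y,Z\rangle)\,dY\qquad(Z\in L).
\]

\begin{lem}\label{l:kirillov}
\begin{enumerate}[\rm(i)]
\item $e_\Omega$ is a self-adjoint central idempotent in the Hecke algebra of $\exp L$. A smooth representation $V$ is the direct sum of the spaces $V_\Omega:=e_\Omega V$, where $\Omega$ runs over the minimal nonempty $L$-admissible sets.
\item Let $\Omega,\Omega'$ be admissible for possibly different small lattices. Then $e_\Omega*e_{\Omega'}=0$ if $\Omega\cap\Omega'=\emptyset$, and $e_\Omega*e_{\Omega'}=e_\Omega$ if $\Omega\subset\Omega'$.
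\item If $\Omega$ is minimal and $Y\in\Omega$, then each irreducible representation $\tau$ of $\exp L$ with $\tau(e_\Omega)\neq0$ satisfies
\[
[L:pL]\,(\dim\tau)^2\ge[L:\{Z\in L:[Z,Y]\in(pL)^\perp\}].
\]
\end{enumerate}
\end{lem}
\begin{proof}
By \cite[\S2.2]{BS}, applied to the series $p^{-1}\log(e^{pX}e^{pY})$, there are Lie series $U,U'$, whose terms of degree $j$ have valuation at least $-(j-1)/(p-1)$, such that
\[
\log(e^{pX}e^{pY})=e^{\ad U(X,Y)}pX+e^{\ad U'(X,Y)}pY .
\]
This holds for every $p$. The series converge on $L\times L$ with values in $L$, and $(X,Y)\mapsto(e^{\ad U}X,e^{\ad U'}Y)$ is an isometry of $L\times L$. Hence group convolution and additive convolution agree on $\exp(L)$-invariant functions on $pL$. This gives (i).

For self-adjoint idempotents $e,e'$ we have $\|e*e'\|_2^2=(e*e')(1)$ and $\|e-e*e'\|_2^2=e(1)-(e*e')(1)$. Plancherel's formula on $\g$ gives $(e_\Omega*e_{\Omega'})(1)=\vol(\Omega\cap\Omega')$, whence (ii).

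In (iii), $e_\Omega$ is the sum of the central idempotents of a single $\exp(L)$-orbit of irreducible representations of $\exp(pL)$. There are at most $[L:pL]$ of them, and the squares of their dimensions add up to $|\Omega/(pL)^\perp|$. This is the displayed index, since $e^ZY-Y\in(pL)^\perp$ if and only if $[Z,Y]\in(pL)^\perp$.
\end{proof}

\section{Pseudo-coefficients in arbitrary residue characteristic}

\subsection{Minimal types}
Let $\cC'$ be the ball in $\cX$ about $o$ whose radius exceeds that of $\cC$ by three times the diameter of a chamber of $\cB_E$. Choose $a=O(1)$ such that $L:=\varpi^a\g_{o,0}$ lies in $p^2\g_{x,0}$ for all $x\in\cC'$. Then $L$ is small and $K:=\exp L$ fixes $\cC'$ pointwise. Next choose $R=q^{a'}\geq1$, with $a'=O(1)$ an integer, such that $\|Z\|_x\le R$ for all $Z\in(pL)^\perp$ and $x\in\cC'$.

For an endomorphism $u$ of a normed space with an orthogonal basis, put
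\[
\mu_j(u):=\max_{0\le i\le j}\|\wedge^iu\|,\qquad\mu(u):=\max_j\mu_j(u).
\]
Expanding minors shows that $\mu_j(u+u')=\mu_j(u)$ when $\|u'\|\le1$. For $x\in\cX$ and $Y\in\g$ define, using the norm $\|\cdot\|_x$ on $\g_E$,
\[
\beta(x,Y):=\sum_{j=1}^n\log_q\mu_j(\varpi^{a'}\ad Y).
\]
Let $\beta^{\rm sp}(Y)$ be the same sum with spectral radii in place of norms. The following properties are immediate in a Chevalley basis.
\begin{enumerate}[(a)]
\item $\beta(gx,gY)=\beta(x,Y)$, and $\beta(x,Y+Z)=\beta(x,Y)$ if $\|Z\|_x\le R$.
\item On an apartment with special vertex $x_0$, the function $\beta(\cdot,Y)$ is a finite maximum of functions $t+\chi(x-x_0)$. Here $t\in e_E^{-1}\Z$, and $\chi$ lies in a finite subset $\Phi^\sharp$ of the root lattice depending only on $\Phi$. In particular $\beta(\cdot,Y)$ is convex and continuous.
\item $\beta(x,Y)\ge\beta^{\rm sp}(Y)$ term by term, with equality if $Y$ is diagonal at $x$.
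\end{enumerate}
Here $H\in\g_E$ is called \emph{diagonal at $x$} if $H\in\Lie T$ for a split maximal $E$-torus $T$ whose apartment contains $x$.

\begin{lem}\label{l:diagonal}
Let $Y\in\g$ be regular semisimple with $\beta(x,Y)=\beta^{\rm sp}(Y)$. Then $\|Y-H\|_x\le R$ for some $H$ diagonal at $x$.
\end{lem}
\begin{proof}
Take a Borel subgroup over $E$ whose Lie algebra contains $Y$. By the Iwasawa decomposition it contains a split maximal torus $T$ whose apartment contains $x$. Write $Y=H+N$ with $H\in\Lie T$ and $N=\sum_{\alpha>0}N_\alpha$. Choose $T$ so that $t:=\max(R,\|N\|_x)$ is minimal, and suppose that $t>R$.

If $|\alpha(H)|\ge t$, we can remove $N_\alpha$ by conjugating with an element of the root group of $\alpha$ that fixes $x$. This does not increase $\|N\|_x$, and otherwise alters only components of greater height. Proceeding by height, we may assume that $N$ lies in $\mathfrak l:=\Lie T\oplus\bigoplus_{|\alpha(H)|<t}\g_{E,\alpha}$. By minimality we still have $\|N\|_x=t$.

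Now $\ad Y$ preserves $\mathfrak l$ and its orthogonal complement $\mathfrak l':=\bigoplus_{|\alpha(H)|\ge t}\g_{E,\alpha}$. As $G$ is adjoint, every root takes the value $1$ on $X_*(T)$, so $\ad Y$ has norm at least $t$ on $\mathfrak l$. With $j=\dim\mathfrak l'$ we get
\[
\|\wedge^{j+1}\ad Y\|_x\ge t\prod_{|\alpha(H)|\ge t}|\alpha(H)| .
\]
Both $R$ and the absolute values of the remaining eigenvalues are less than $t$. So the $(j+1)$-st term of $\beta(x,Y)$ exceeds that of $\beta^{\rm sp}(Y)$, a contradiction.
\end{proof}

Call $Y,Y'$ \emph{$t$-isospectral} if the eigenvalues of $\ad Y$ and $\ad Y'$ can be matched so that they differ by at most $t$. This is an equivalence relation. If $H$ is diagonal at $x$ and $\|Y-H\|_x\le t$, then $Y$ and $H$ are $t$-isospectral. Indeed, the two characteristic polynomials have the same absolute value at every $z\in\bar k$ at distance more than $t$ from the spectrum of $\ad H$. So they have equally many zeros in each closed disc of radius $t$.

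Let $(\pi,V)$ be a discrete series representation of $G(k)$. A \emph{type} of $\pi$ is a minimal $L$-admissible set $\Omega$ with $V_\Omega\ne0$. For $x\in\cC'$, property (a) shows that $\beta(x,\cdot)$ takes a constant value $\beta(x,\Omega)$ on $\Omega$. Put
\[
\beta_\pi:=\min\{\beta(x,\Omega):x\in\cC,\ \Omega\text{ a type of }\pi\}.
\]
The minimum exists because $\cC$ is compact and $\beta$ is proper in $Y$. Fix an element $Y_\pi$ of a type at which it is attained, and put $\Delta_\pi:=\Delta(Y_\pi)$. For $t\ge R$ define
\[
\cN_x(t):=\{Y\in\g:\|Y-H\|_x\le t\text{ for some $H$ diagonal at $x$ and $R$-isospectral to }Y_\pi\}.
\]
This set is compact and $G_x$-stable, and it is $L$-admissible if $x\in\cC$. By the preceding remarks,
\begin{equation}\label{e:size}
t^{-n}\Delta_\pi\le\Delta(Y)\le\mu(\ad Y)\le t^{2n}\Delta_\pi\qquad(Y\in\cN_x(t)).
\end{equation}

\begin{prop}\label{p:minimal}
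We have $\beta_\pi\in e_E^{-1}\Z$. If $x\in\cC$ and $\Omega$ is a type of $\pi$ with $\beta(x,\Omega)=\beta_\pi$, then $\Omega\subset\cN_x(R)$.
\end{prop}
\begin{proof}
Let $y\in\cC'$, and write $y=gy'$ with $y'\in\cC$. By Lemma \ref{l:kirillov}(i) and (ii), $\Omega$ meets $g\Omega'$ for some type $\Omega'$. Hence $\beta(y,\Omega)=\beta(y',\Omega')\ge\beta_\pi$. So for each $Y\in\Omega$ the convex function $\beta(\cdot,Y)$ has a local, hence global, minimum at $x$.

Take $Y$ regular semisimple. It is diagonal at some point of $\cX$, so $\beta_\pi=\beta(x,Y)=\beta^{\rm sp}(Y)\in e_E^{-1}\Z$. By Lemma \ref{l:diagonal}, $Y$ is within $R$ of some $H$ diagonal at $x$. Thus every element of $\Omega$ is within $R$ of a $K$-conjugate of $H$, and is $R$-isospectral to $H$. The same applies to the type containing $Y_\pi$. Since $\pi$ is irreducible, Lemma \ref{l:kirillov}(ii) shows that a conjugate of that type meets $\Omega$. So $H$ is $R$-isospectral to $Y_\pi$.
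\end{proof}

\subsection{Explicit pseudo-coefficients}
Put
\[
\Omega_x:=\{Y\in\g:\beta(x,Y)\le\beta_\pi\},\qquad\cX(Y):=\{x\in\cX:\beta(x,Y)\le\beta_\pi\}.
\]
The set $\Omega_x$ is $gL$-admissible when $x\in g\cC'$. So $V_x:=e_{\Omega_x}V$ is a finite-dimensional representation of $G_x$, and $V_{gx}=\pi(g)V_x$.

We may assume that $\Phi^\sharp$ contains $\Phi$ and is stable under $\mathrm{Aut}(\Phi)$. The hyperplanes $\chi(x-x_0)\in e_E^{-1}\Z$, for $0\ne\chi\in\Phi^\sharp$, subdivide $\cB_E$. Intersecting with $\cX$ gives a $G(k)$-invariant decomposition of $\cX$ into relatively open convex polytopes, which we call cells. By (b) and Proposition \ref{p:minimal}, each $\cX(Y)$ is a closed convex union of cells. So $V_x=V_P$ depends only on the cell $P$ containing $x$, and $V_P\subset V_{P'}$ if $P'$ is a face of $P$, written $P'<P$. We obtain a chain complex on the barycentric subdivision,
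\[
C_j:=\bigoplus_{P_0<\dots<P_j}V_{P_j},
\]
with an augmentation $C_0\to V$.

\begin{prop}\label{p:resolution}
The complex $C_\bullet$ is a resolution of $V$.
\end{prop}
\begin{proof}
The sets $\cX(Y)$ need not be bounded by walls, so \cite{MS} does not apply directly. We use Morse theory as in \cite{BB}. Let $z_P$ be the point of $\overline P$ nearest to $o$, and $h(P):=d(o,z_P)$. Add the vertices $P$ of the barycentric subdivision one at a time, in the lexicographic order of $(h(P),\dim P)$, and filter $C_\bullet$ by the full subcomplexes so obtained.

To compute the graded piece at $P$, choose $g$ such that $P$ meets $g\cC$. Decompose $V=\bigoplus V_\Omega$ according to the minimal $gL$-admissible sets. The closed cells containing $P$ lie in $g\cC'$, where $\cX(Y)$ does not depend on the choice of $Y\in\Omega$. The graded piece is therefore a direct sum over those $\Omega$ with $P\subset\cX(Y)$. Each summand is $V_\Omega$ tensored with the augmented chain complex, shifted by one, of the join of the posets
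\[
P^-:=\{P'<P:z_P\in\overline{P'}\},\qquad P^+_\Omega:=\{P'>P:P'\subset\cX(Y),\ h(P')<h(P)\}.
\]
If $z_P\notin P$, then $P^-$ has a least element and the summand is acyclic.

If $z_P\in P$, then $P^-$ is empty. For small $\eta>0$ consider the convex set
\[
U:=\{x\in\cX(Y):d(x,z_P)<\eta,\ d(x,o)<h(P)\}.
\]
It is covered by the nonempty convex sets $U\cap\overline{P'}$, for $P'\in P^+_\Omega$. This cover has the same nerve as the cover of $P_\Omega^+$ by the cones $\{P''\le P'\}$, and in both covers all nonempty intersections are contractible. So $P^+_\Omega$ is homotopy equivalent to $U$. The summand is thus acyclic unless $U=\emptyset$, in which case it is $V_\Omega$ in degree $0$.

It follows that $H_j(C_\bullet)=0$ for $j>0$, and that $H_0(C_\bullet)$ is the direct sum of the $V_\Omega$ over these exceptional pairs $(P,\Omega)$. For such a pair and any $Y\in\Omega$, convexity shows that $z_P\in P$ is the point of $\cX(Y)$ nearest to $o$. So $Y$ determines $P$, and the sets $\Omega$ in distinct exceptional pairs are disjoint. By Lemma \ref{l:kirillov}(ii) the corresponding subspaces of $V$ are orthogonal. Hence $H_0(C_\bullet)\to V$ is injective. It is nonzero by the definition of $\beta_\pi$, so it is surjective.
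\end{proof}

Let $\mathcal R\subset\cC$ be a set of representatives for the $G(k)$-orbits of barycentres of simplices of the subdivision. Since $\cC$ has radius $O(1)$ and $[E:k]=O(1)$, we have $|\mathcal R|\lesssim1$. Put
\begin{equation}\label{e:f}
f_\pi:=\sum_{x\in\mathcal R}\pm\vol(G_x)^{-1}\,\overline{\tr(\,\cdot\,|V_x)}\,\mathbf 1_{G_x},
\end{equation}
where the sign is the parity of the dimension of the simplex. Each $C_j$ is a finite sum of the projective modules compactly induced from the $V_x$. So $\tr\pi'(f_\pi)=\sum_j(-1)^j\dim\mathrm{Ext}^j(\pi,\pi')$ for irreducible $\pi'$. For tempered $\pi'$ this equals $\delta_{\pi,\pi'}$ by \cite[III.4.1, III.4.6]{SS}. Thus $f_\pi$ is a pseudo-coefficient, and $f_\pi(1)=\deg(\pi)$. All pseudo-coefficients of $\pi$ have the same orbital integrals, and these vanish at non-elliptic semisimple elements; see \cite[\S3.1]{KST}.

\subsection{A bound on orbital integrals with the optimal exponent}

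\begin{thm}\label{t:local}
For every finite place $v$, every discrete series representation $\pi$ of $G(k)$, and every elliptic semisimple $\gamma\neq1$,
\[
|O_\gamma(f_\pi)|\lesssim_\gamma\deg(\pi)^{1-\nu}.
\]
\end{thm}

The proof needs two estimates on compact groups, which are established in Section \ref{s:proof}.

\begin{prop}\label{p:compact}
Let $x\in\cC$.
\begin{enumerate}[\rm(i)]
\item $\vol(\cN_x(R))\lesssim\Delta_\pi$.
\item Let $V'$ be a finite-dimensional smooth representation of $G_x$ on which $e_{\cN_x(R)}$ is the identity. For semisimple $1\neq\gamma\in G_x$,
\[
|\tr(\gamma|V')|\lesssim_\gamma\Delta_\pi^{(1-\nu)/2}\operatorname{length}_K(V').
\]
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:local}]
Let $x\in\mathcal R$. By Proposition \ref{p:minimal}, all types occurring in $V_x$ lie in $\cN_x(R)$. For $Y$ in such a type, the index in Lemma \ref{l:kirillov}(iii) is $\gtrsim\mu(\ad Y)$, by the theory of elementary divisors. So by \eqref{e:size} each irreducible $K$-constituent of $V_x$ has dimension $\gtrsim\Delta_\pi^{1/2}$. These dimensions are powers of $p$. Hence all the integers $\dim V_x$ are divisible by one power of $p$ that is $\gtrsim\Delta_\pi^{1/2}$. Now
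\[
\vol(K)\deg(\pi)=\sum_{x\in\mathcal R}\pm\frac{\dim V_x}{[G_x:K]} .
\]
Each index is $\lesssim1$, and its prime-to-$p$ part divides $|\mathrm{GL}_n(\F_q)|$. So the indices have a common multiple $\lesssim1$. As the sum is nonzero, we conclude that
\begin{equation}\label{e:degree}
\deg(\pi)\gtrsim\Delta_\pi^{1/2}.
\end{equation}
The Plancherel formula for the idempotent $e_{\cN_x(R)}$ gives
\[
\deg(\pi)\dim V_x\le e_{\cN_x(R)}(1)=\vol(\cN_x(R))\lesssim\Delta_\pi .
\]
Therefore $\dim V_x\lesssim\Delta_\pi^{1/2}$, and so $\operatorname{length}_K(V_x)\lesssim1$. By Proposition \ref{p:compact}(ii) and \eqref{e:f}, we have $|f_\pi|\lesssim_\gamma\Delta_\pi^{(1-\nu)/2}$ on the class of $\gamma$. On the support of $f_\pi$ we have $\|\Ad g\|_o\lesssim1$. The theorem follows from Lemma \ref{l:orbital} and \eqref{e:degree}.
\end{proof}

\section{Proof of Proposition \ref{p:compact}}\label{s:proof}

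Fix $x\in\cC$ and a semisimple $\gamma\in G_x$, possibly trivial. Let $\pr:\g\to\ii$ be the projection along $\m$, and put $b:=\det(1-\gamma|\m)\in\cO$, so that $|b|=D(\gamma)$. Write the characteristic polynomial of $\gamma$ on $\m$ as $b-(1-z)Q(z)$ with $Q\in\cO[z]$. Then
\begin{equation}\label{e:Q}
b(1-\pr)=(1-\gamma)Q(\gamma)\quad\text{on }\g .
\end{equation}
Hence $\Lambda:=b(\g_{x,0}\cap\ii)\oplus b(\g_{x,0}\cap\m)$ contains $b^2\g_{x,0}$, and is a $\gamma$-stable lattice closed under the bracket. Choose $\delta\in p^3b^2\cO$ with $|\delta|^{-1}\lesssim_\gamma1$ such that $L':=\delta\Lambda\subset L$. Then $L'=L'_\ii\oplus L'_\m$ is small. The group $K':=\exp L'$ has index $\lesssim_\gamma1$ in $K$. Likewise $\exp(L'_E)$ has index $\lesssim_\gamma1$ in $G(E)_x$, where $L'_E:=L'\otimes\cO_E$. The norm defined by $L'_E$ agrees with $\|\cdot\|_x$ up to factors $\lesssim_\gamma1$.

We use twice that, for a direct sum decomposition of a small lattice, the map $(Z,Z')\mapsto\log(e^Ze^{Z'})$ is an isometry of that lattice. This follows from the bound $-(j-1)/(p-1)$ for the valuation of the terms of degree $j$ in the Campbell--Hausdorff series.

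\begin{lem}\label{l:volume}
Let $R\le t\lesssim_\gamma1$. The volume of $\ii\cap\cN_x(t)$ in $\ii$ is $\lesssim\Delta_\pi$ if $\gamma=1$, and $\lesssim_\gamma\Delta_\pi^{1-\nu}$ if $\gamma\ne1$.
\end{lem}
\begin{proof}
Choose $L'':=\varpi^{-j}L'$, with $1\le q^j\lesssim_\gamma1$, such that $L''_E$ contains the ball of radius $t$ for $\|\cdot\|_x$. The group $G(E)_x$ is transitive on the apartments containing $x$. In the Cartan subalgebra of one of them, the elements $R$-isospectral to $Y_\pi$ lie in at most $n^r$ balls of radius $R$. Hence $\cN_x(t)$ is covered by $\lesssim_\gamma1$ orbits of the group $\exp(L'_E)\ltimes L''_E$. It suffices to treat the orbit of one point $Y\in\ii\cap\cN_x(t)$. We claim that
\begin{equation}\label{e:descent}
\ii\cap\bigl(\exp(L'_E)Y+L''_E\bigr)=\exp(L'_\ii)Y+(L''\cap\ii).
\end{equation}
Write $\cO_E=\cO\oplus\cO'$ as $\cO$-modules, and put $\mathfrak b:=\m\oplus(\g\otimes_\cO\cO')$. Then $\g_E=\ii\oplus\mathfrak b$, compatibly with $L'_E$, and $[\ii,\mathfrak b]\subset\mathfrak b$. Write an element of $\exp(L'_E)$ as $e^Ze^{Z'}$ with $Z\in L'_\ii$ and $Z'\in L'_E\cap\mathfrak b$. If it maps $Y$ into $\ii+L''_E$, then so does $e^{Z'}$. But $e^{Z'}Y-Y$ is the sum of $[Z',Y]\in\mathfrak b$ and a term whose $L'_E$-norm is at most $|p|$ times as large. So $[Z',Y]\in L''_E$ and $e^{Z'}Y\in Y+L''_E$. This proves \eqref{e:descent}.

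The volume of the set \eqref{e:descent} is
\[
\vol(L''\cap\ii)\,[L'_\ii:\{Z\in L'_\ii:[Z,Y]\in L''\}]\lesssim_\gamma\mu(\ad Y|\ii),
\]
where $\mu$ now refers to the norm defined by $L'$. By \eqref{e:size},
\[
\mu(\ad Y|\ii)\,\mu(\ad Y|\m)=\mu(\ad Y)\lesssim_\gamma\Delta_\pi .
\]
This settles the case $\gamma=1$. If $\gamma\neq1$, take a maximal torus of $I$ whose Lie algebra contains the semisimple part of $Y$. It contains $\gamma$. Since norms dominate spectral radii, Lemma \ref{l:roots} and \eqref{e:size} give $\mu(\ad Y|\m)\gg\Delta(Y)^\nu\gtrsim_\gamma\Delta_\pi^\nu$.
\end{proof}

The next lemma is a twisted analogue of the Kashiwara--Vergne type identity from \cite{BS} used in Lemma \ref{l:kirillov}.

\begin{lem}\label{l:commutator}
There is an isometry $X\mapsto X^*$ of $L'_\m$ such that $\log(e^Xe^{-\gamma X})$ is $G_x$-conjugate to $(1-\gamma)X^*$.
\end{lem}
\begin{proof}
We rescale and take $X\in\Lambda\cap\m$. Let $\cL$ consist of the maps $\Lambda\cap\m\to\Lambda$ given by series of Lie monomials in $X,\gamma X,\dots,\gamma^{n-1}X$, with coefficients in $\cO$ tending to zero. Let $\cL'$ consist of those involving only monomials of degree at least $2$. All these maps are $1$-Lipschitz. We have $\gamma^{\pm1}\cL=\cL$, $[\cL,\cL]\subset\cL'$, and $\cL'=\sum_{j<n}[\gamma^jX,\cL]$. From \eqref{e:Q} and $\pr\circ\gamma=\pr$ we get
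\[
b\pr[\gamma^jX,U]=\pr[(1-\gamma)X,\,Q(\gamma^{-1})\gamma^{-j}U].
\]
Therefore
\begin{equation}\label{e:solve}
b\pr\cL'\subset\pr[\cL,(1-\gamma)X].
\end{equation}
Put $\eta:=p^2b$ and $Z_0:=\delta^{-1}\log(e^{\delta X}e^{-\delta\gamma X})$. By the choice of $\delta$ we have $Z_0\in(1-\gamma)X+\eta b\cL'$. Suppose inductively that
\[
Z_i\in(1-\gamma)X+\eta\cL',\qquad\pr Z_i\in p^i\eta b\pr\cL'.
\]
By \eqref{e:solve} there is $U_i\in p^i\eta\cL$ with $\pr(Z_i+[U_i,(1-\gamma)X])=0$. Then
\[
Z_{i+1}:=e^{\ad U_i}Z_i\in Z_i+[U_i,(1-\gamma)X]+p^{i-1}\eta^2\cL'.
\]
Since $p^{i-1}\eta^2=p^{i+1}\eta b$, the induction continues.

The limit $Z_\infty$ takes values in $\m$ and is pointwise $G_x$-conjugate to $Z_0$. It differs from $(1-\gamma)X$ by $\eta$ times a $1$-Lipschitz map to $\Lambda\cap\m$. So $X^*:=b^{-1}Q(\gamma)Z_\infty(X)$ differs from $X$ by $p^2$ times such a map, and defines an isometry. By \eqref{e:Q}, $Z_\infty(X)=(1-\gamma)X^*$.
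\end{proof}

\begin{proof}[Proof of Proposition \ref{p:compact}]
Part (i) is the case $\gamma=1$ of Lemma \ref{l:volume}. For (ii), choose $R\le t\lesssim_\gamma1$ such that $\cN:=\cN_x(t)$ is $L'$-admissible. Then $e_\cN$ is the identity on $V'$, by Lemma \ref{l:kirillov}(ii). For each $\gamma$-stable irreducible representation $\tau$ of $K'$ with $\tau(e_\cN)\ne0$, let $\gamma_\tau$ be a unitary operator on $\tau$ implementing conjugation by $\gamma$. Only these $\tau$ contribute to the trace of $\gamma$, so
\[
|\tr(\gamma|V')|\le[K:K']\operatorname{length}_K(V')\max_\tau|\tr\gamma_\tau| .
\]
By Schur orthogonality,
\[
\sum_\tau|\tr\gamma_\tau|^2=\int_{K'}e_\cN(g\gamma g^{-1}\gamma^{-1})\,dg .
\]
Write $g=e^Xe^{X'}$ with $X\in L'_\m$ and $X'\in L'_\ii$, so that the commutator is $e^Xe^{-\gamma X}$. As $\cN$ is $G_x$-stable, Lemma \ref{l:commutator} turns the integral into
\[
\vol(L'_\ii)\int_{L'_\m}\int_\cN\psi(-\langle Y,(1-\gamma)X\rangle)\,dY\,dX
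=\vol(L')\vol\{Y\in\cN:(1-\gamma^{-1})Y\in L'^\perp\}.
\]
For $Y$ in the last set, \eqref{e:Q} gives $\|Y-\pr Y\|_x\lesssim_\gamma1$. Hence $\pr Y\in\ii\cap\cN_x(t')$ with $t'\lesssim_\gamma1$. By Lemma \ref{l:volume}, $\sum_\tau|\tr\gamma_\tau|^2\lesssim_\gamma\Delta_\pi^{1-\nu}$.
\end{proof}

\section{Large residue characteristic and horizontal families}\label{s:large}

In this section we discard finitely many places, depending only on $G$ and $F$. So $G$ and $k$ are unramified and $p$ is large.

\begin{prop}\label{p:large}
Let $\pi$ be a supercuspidal or Steinberg representation of $G(k)$, and let $\gamma\neq1$ be elliptic semisimple with $D(\gamma)=1$. Then $\deg(\pi)\gg q^{1/2}$, and
\begin{enumerate}[\rm(i)]
\item $O_\gamma(f_\pi)\ll q^{(\nu n-1)/2}\deg(\pi)^{1-\nu}$;
\item $O_\gamma(f_\pi)\ll\deg(\pi)^{1-1/n}$;
\item if $\pi$ is a regular supercuspidal, then $O_\gamma(f_\pi)\ll\deg(\pi)^{1-\nu}$ for $\Phi\neq A_1$, and $O_\gamma(f_\pi)\ll\deg(\pi)^{1/4}$ for $\Phi=A_1$.
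\end{enumerate}
\end{prop}

\subsection{Yu's coefficients}
By \cite{Yu,Fin21a,Fin21b}, every supercuspidal representation is compactly induced from a representation $\rho\otimes\kappa$ of a group
\[
J=G^0_xG^1_{x,r_0/2}\cdots G^\ell_{x,r_{\ell-1}/2}.
\]
Here $G^0\subsetneq\dots\subsetneq G^\ell=G$ are tame twisted Levi subgroups with anisotropic centres, $x$ is a vertex in the building of $G^0$, and $0<r_0<\dots<r_{\ell-1}$. Let $J^+$ be the pro-$p$ group obtained on replacing $G^0_x$ by $G^0_{x,0+}$. Let $\mathsf G$ be the connected reductive quotient of $G^0$ at $x$. The group $J/J^+$ contains $\mathsf G(\F_q)$ with index $O(1)$, and $\rho$ is an irreducible cuspidal representation of it.

Let $\n^i$ be the orthogonal complement of $\g^i$ in $\g^{i+1}$. Then $J^+=\exp(\g^0_{x,0+}\oplus\bigoplus_i\n^i_{x,r_i/2})$. The datum provides generic elements $\Gamma_i$ in the centre of $\g^i$, such that $\ad\Gamma_i$ multiplies the norm on $\n^i_E$ by $q^{r_i}$. Up to a character, $\kappa$ is a Heisenberg--Weil representation for the symplectic space $\mathsf V:=\bigoplus_i\n^i_{x,r_i/2}/\n^i_{x,r_i/2+}$. So $|\tr\kappa(g)|^2=|\mathsf V^g|$ for $g\in G^0_x$, by \cite{How73}. The function
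\[
f:=\vol(J)^{-1}\,\overline{\tr(\rho\otimes\kappa)}\,\mathbf 1_J
\]
is a pseudo-coefficient. For semisimple $\gamma\in G^0_x$ with $D(\gamma)=1$, put
\[
n_\gamma:=\dim\ii,\qquad d_\gamma:=\dim(\Lie\mathsf G)^\gamma,\qquad w_\gamma:=\sum_ir_i\dim(\n^i\cap\ii).
\]
We omit the subscript when $\gamma=1$.

\begin{lem}\label{l:yu}
For semisimple $\gamma\in G^0_x$ with $D(\gamma)=1$,
\begin{equation}\label{e:yu}
\frac{|\tr\kappa(\gamma)|}{\vol(I(k)\cap J)}\asymp q^{(n_\gamma-d_\gamma+w_\gamma)/2}.
\end{equation}
If $\gamma\in J$ is semisimple with $D(\gamma)=1$, then it has a $G(k)$-conjugate $\gamma'\in G^0_x$ such that
\[
O_\gamma(f)\ll|\tr\rho(\gamma')|\,q^{(n_{\gamma'}-d_{\gamma'}+w_{\gamma'})/2}.
\]
Both statements also hold when $\ell=0$, $x$ is any point, and $\rho$ is any representation of $J/J^+$.
\end{lem}

For $\gamma=1$, \eqref{e:yu} is a weak form of Schwein's formula for the formal degree \cite{Sch}.

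\begin{proof}
Each $1-\alpha(\gamma)$ is zero or a unit. So the part $s$ of order prime to $p$ in the topological Jordan decomposition of $\gamma$ has connected centralizer $I$. By \eqref{e:Q}, every $\gamma$-stable lattice splits along $\g=\ii\oplus\m$.

Suppose that $\gamma\in G^0_x$. Let $\mathfrak a$ be $\g^0\cap\ii$ or $\n^i\cap\ii$. Since $\g_{x,t}^\perp=\g_{x,(-1-t)+}$, we have $\vol(\mathfrak a_{x,t})\vol(\mathfrak a_{x,(-t)+})=q^{-\dim\mathfrak a}$. In the first case take $t=0$, to get $\vol(\mathfrak a_{x,0+})^{-2}=q^{\dim\mathfrak a+d_\gamma}$. In the second case $\ad\Gamma_i$ maps $\mathfrak a_{x,r_i/2+}$ onto $\mathfrak a_{x,(-r_i/2)+}$, so
\[
\vol(\mathfrak a_{x,r_i/2})\vol(\mathfrak a_{x,r_i/2+})=q^{-(1+r_i)\dim\mathfrak a}.
\]
Multiplying, $|\mathsf V^\gamma|^{1/2}/\vol(I(k)\cap J^+)=q^{(n_\gamma+d_\gamma+w_\gamma)/2}$. As $s$ has order prime to $p$, its centralizer in $J$ maps onto its centralizer in $J/J^+$, which has order $\asymp q^{d_\gamma}$. This proves \eqref{e:yu}.

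Now let $\gamma\in J$. By the Schur--Zassenhaus theorem we may conjugate by $J^+$ so that $s\in G^0_x$. The fixed points of $s$ in the building of $G^0$ form the building of its connected centralizer in $G^0$ \cite[Thm.~1.9]{PY}. So that centralizer has a maximal $k$-torus $T$ whose apartment over $E$ contains $x$. Then $T$ is a maximal torus of $I$, so $\gamma\in T$, and in particular $\gamma\in G^0_x$.

There are $O(1)$ such tori up to conjugacy under $G^0_x$. Indeed, $G^0$ has $O(1)$ classes of maximal $k$-tori. For each of them, the Galois-fixed points of $G(E)x$ in its apartment form at most $|W|$ cosets of $e_E^{-1}X_*(T)^{\Gal(E/k)}$, hence $O(1)$ orbits under $T(k)$. Each torus contains at most $|W|$ conjugates of $\gamma$. So the class of $\gamma$ meets $J$ in $O(1)$ classes of $J$, all represented in $G^0_x$. The class of $\gamma'$ contributes $\ll|\tr(\rho\otimes\kappa)(\gamma')|/\vol(I_{\gamma'}(k)\cap J)$ to $O_\gamma(f)$. Now apply \eqref{e:yu}.
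\end{proof}

\subsection{Proof of Proposition \ref{p:large}}
First let $\pi$ be supercuspidal. By Lemma \ref{l:yu},
\begin{equation}\label{e:degyu}
\deg(\pi)\asymp\dim(\rho)\,q^{(n-d+w)/2}\ll q^{(n+w)/2}.
\end{equation}
Either $d<n$, or $x$ is hyperspecial in $G^0=G$ and $\dim\rho\gg q$. So $\deg(\pi)\gg q^{1/2}$. We may assume that $O_\gamma(f)\neq0$ and $\gamma=\gamma'$. With $r_{-1}=0$ we have $w=\sum_i(r_i-r_{i-1})\dim(\g/\g^i)$, and similarly for $w_\gamma$. Applying \eqref{e:nu} to each $G^i$ gives
\begin{equation}\label{e:w}
w_\gamma\le(1-\nu)w .
\end{equation}
We claim that
\begin{equation}\label{e:ratio}
O_\gamma(f)\ll q^{-(1+\nu w)/2}\deg(\pi).
\end{equation}
Note that $d-d_\gamma$ is the dimension of $(\g^0\cap\m)_{x,0}/(\g^0\cap\m)_{x,0+}$, which is at most $\dim\m=n-n_\gamma$. If it is smaller, then \eqref{e:ratio} follows from Lemma \ref{l:yu}, \eqref{e:w} and $|\tr\rho(\gamma)|\le\dim\rho$.

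Otherwise $\m\subset\g^0$, and the filtration on $\m$ jumps only at integers. Since $\m+[\m,\m]$ is a nonzero ideal of $\g$, we get $G^0=G$. The graded Lie algebra $\bigoplus_{t\in\mathbb R/\Z}\g_{x,t}/\g_{x,t+}$ is geometrically the simple Lie algebra of type $\Phi$ in characteristic $p$ \cite[\S4]{RY}. By the same argument it is generated by its $\m$-part, which lies in degree $0$. Hence $d=n$, and $J/J^+=\mathsf G(\F_q)$ with $\mathsf G$ absolutely simple and adjoint. Gluck's theorem \cite{Glu} bounds the ratio $|\chi(g)|/\chi(1)$ by $O(q^{-1/2})$, for nonlinear irreducible characters $\chi$ and noncentral elements $g$ of such a group. It applies to $\rho$ and the image of $\gamma$, and completes the proof of \eqref{e:ratio}. Parts (i) and (ii) follow from \eqref{e:ratio}, \eqref{e:degyu} and $\nu\ge1/n$.

Suppose next that $\pi$ is regular, and let $\mathsf r$ be the absolute rank of $\mathsf G$. Then $\rho$ is induced, from a subgroup of index $O(1)$, from an extension of an irreducible Deligne--Lusztig representation of $\mathsf G(\F_q)$. So $\dim\rho\asymp q^{(d-\mathsf r)/2}$. By the character formula \cite[Prop.~3.4.24]{Kal}, $\tr\rho(\gamma)$ is a sum of $O(1)$ terms. Each is a number of modulus one times the value of a Green function of the connected centralizer of $s$ in $\mathsf G$. When a term occurs, this centralizer has rank $\mathsf r$ and dimension $d_\gamma$. Hence $\tr\rho(\gamma)\ll q^{(d_\gamma-\mathsf r)/2}$, and
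\[
O_\gamma(f)\ll q^{(n_\gamma-\mathsf r+w_\gamma)/2},\qquad\deg(\pi)\asymp q^{(n-\mathsf r+w)/2}.
\]
If $\Phi\ne A_1$, then $n_\gamma-\mathsf r\le(1-\nu)(n-\mathsf r)$ by \eqref{e:table}, and (iii) follows from \eqref{e:w}. If $\Phi=A_1$, then $n_\gamma=1$ and $w_\gamma=0$. For $\mathsf r=1$ the orbital integral is $O(1)$. For $\mathsf r=0$ it is $O(q^{1/2})$, while $G^0$ is a ramified torus, $w\ge1$ and $\deg(\pi)\gg q^2$.

Finally let $\pi$ be the Steinberg representation, so that $\deg(\pi)\asymp q^{(n-r)/2}$. Up to sign, the Euler--Poincar\'e function of \cite{Kot88} is a pseudo-coefficient. It is a signed sum of $O(1)$ functions $f$ with $\ell=0$ and $\rho$ a sign character. By Lemma \ref{l:yu} and \eqref{e:table}, its orbital integral is $\ll q^{n_\gamma/2}\le q^{(n-2r)/2}$. So \eqref{e:ratio} and the upper bound in \eqref{e:degyu} hold with $w=0$, and (i) and (ii) follow as before. \qed

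\section{Automorphic equidistribution}\label{s:global}

\subsection{The trace formula}
Let $f_\xi$ be the sum of pseudo-coefficients of the members of $\Pi_\infty(\xi)$. Put $f_\sigma:=\prod_{v\in S}f_{\sigma_v}$ and
\[
\varphi:=\phi\cdot f_\sigma\cdot\vol(K_{S_0})^{-1}\mathbf 1_{K_{S_0}}\cdot f_\xi .
\]
Arthur's simple trace formula \cite[Cors.~7.3, 7.4]{Art88} gives
\begin{equation}\label{e:TF}
\sum_{\pi\in\cF}\tr\pi^\fS(\phi)=\sum_\gamma\iota(\gamma)^{-1}\vol\bigl(I_\gamma(F)\backslash I_\gamma(\A_F)\bigr)\,O_\gamma(\varphi).
\end{equation}
Here $\gamma$ runs over the elliptic semisimple classes of $G(F)$, and $\iota(\gamma)$ is the index of $I_\gamma(F)$ in the centralizer of $\gamma$. The spectral side is identified as in \cite[Lems.~5.1, 6.3]{KST}: the regularity of $\xi$ excludes unitary representations outside $\Pi_\infty(\xi)$ at infinity, and the trivial representation at isotropic Steinberg places. The term $\gamma=1$ equals $cM\phi(1)$, where
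\[
c:=\frac{\vol(G(F)\backslash G(\A_F))}{\vol(K_{S_0})}\cdot\frac{f_\xi(1)}{\dim\xi}>0
\]
is independent of $S$, $\xi$ and $\sigma$.

We use self-dual measures on the centralizers at the infinite places too. There $O_\gamma(f_\xi)$ vanishes unless $\gamma$ is elliptic, and then
\begin{equation}\label{e:real}
O_\gamma(f_\xi)=(-1)^{q(G_\infty)+q(I_{\gamma,\infty})}\,c_\gamma\tr\xi(\gamma)
\end{equation}
by \cite{Art89}. Here $q(\cdot)$ is half the dimension of the symmetric space, and $c_\gamma>0$ takes finitely many values. At each infinite place let $H$ correspond to the infinitesimal character of $\xi_v$ under the Killing form, so that $\dim\xi_v\asymp\Delta(H)^{1/2}$. For $\gamma\ne1$, Weyl's character formula at singular elements and Lemma \ref{l:roots} give
\begin{equation}\label{e:weight}
D_v(\gamma)^{1/2}|\tr\xi_v(\gamma)|\ll\sum_{u\in W}\prod_{\alpha(\gamma)=1}|\alpha(uH)|^{1/2}\ll(\dim\xi_v)^{1-\nu}.
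\end{equation}

\subsection{Proof of Theorem \ref{t:main}}
We bound the terms $\gamma\ne1$ that contribute to \eqref{e:TF}, in three steps.

\emph{Step 1: characteristic polynomials.} For $v\notin\fS$, the Cartan decomposition shows that $\|\Ad g\|_o\le\|\phi_v\|_1$ on the support of $\phi_v$. At $v\in\fS$ the eigenvalues of $\Ad\gamma$ have absolute value $1$. Hence the characteristic polynomial of $\Ad\gamma$ takes $\ll\|\phi\|_1^{O(1)}$ values, uniformly in $S$. Fix one of them.

Let $\Sigma$ be the set of finite places $v$ that lie in $S_0$, or were discarded in Section \ref{s:large}, or satisfy $\|\phi_v\|_1>1$ or $D_v(\gamma)\ne1$. It depends only on the characteristic polynomial. The product formula for $\det(1-\gamma|\m)\in F^\times$ gives
\begin{equation}\label{e:Sigma}
q_\Sigma\prod_{\text{all }v}\max(1,D_v(\gamma)^{-1})\ll\|\phi\|_1^{O(1)} .
\end{equation}
Call a finite place \emph{good} if it is outside $\Sigma\cup S$. At a good place, \cite[Prop.~7.1, Cor.~7.3]{Kot86} shows that $I_\gamma$ is unramified and that the stable conjugates of $\gamma$ in $K_v$ form one $K_v$-class. It also shows that $O_\gamma(\mathbf 1_{K_v})=1$ for the measures giving hyperspecial subgroups volume $1$.

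\emph{Step 2: rational classes.} Let $\tau(I_\gamma)$ be the Tamagawa number. We claim that
\begin{equation}\label{e:count}
\sum_\gamma\tau(I_\gamma)\le O(1)^{|\Sigma\cup S|}\ll_\epsilon(q_\Sigma q_S)^\epsilon,
\end{equation}
where the sum is over the contributing classes with the given characteristic polynomial. These lie in $O(1)$ geometric classes.

The stable classes in the geometric class of $\gamma$ are distinguished by elements of $H^1(F,A_\gamma)$. Here $A_\gamma$ is the component group of the centralizer, which embeds in the centre of the simply connected cover of $G$. At a good place, two contributing elements lie in unramified maximal tori, so they are conjugate over an unramified extension. Thus only classes unramified at the good places occur, and by class field theory there are $O(1)^{|\Sigma\cup S|}$ of them.

Within one stable class, Kottwitz's result and Lang's theorem show that the contributing classes come from elements of $H^1(F,I_\gamma)$ that are trivial at all good places. At each other place $|H^1(F_v,I_\gamma)|=O(1)$. The Tamagawa number is constant on the stable class, and
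\[
\tau(I_\gamma)\,|\ker^1(F,I_\gamma)|=|\pi_0(Z(\hat I_\gamma)^{\Gal(\bar F/F)})|=O(1)
\]
by \cite{Kot88}. This proves \eqref{e:count}.

\emph{Step 3: a single term.} Let $\chi$ be the Artin character of $X^*(I_\gamma)$. It has no trivial constituent, because $\gamma$ is elliptic. The Tamagawa measure is the product of the self-dual measures, regularized by the factors $L_v(1,\chi)$. So, writing $L_v=1$ at infinite places, the term of $\gamma$ is at most
\[
\tau(I_\gamma)\,L(1,\chi)\prod_vL_v(1,\chi)^{-1}|O_\gamma(\varphi_v)| .
\]
(At $S_0$ we majorize $\varphi$ by a product function.) The factor at a good place is $1+O(q_v^{-2})$, by the formula for the order of a finite reductive group. At the other places $L_v(1,\chi)^{-1}\le2^r$.

The splitting field of $\chi$ has bounded degree and is unramified at the good places, so its discriminant is $(q_\Sigma q_S)^{O(1)}$. Artin induction and the Brauer--Siegel theorem give $L(1,\chi)\ll_\epsilon(q_\Sigma q_S)^\epsilon$.

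We bound the remaining orbital integrals by \eqref{e:real} and \eqref{e:weight} at infinity, by Lemma \ref{l:orbital} on $\Sigma\setminus S$, by Theorem \ref{t:local} on $S\cap\Sigma$, and by Proposition \ref{p:large} on $S\setminus\Sigma$. By \eqref{e:Sigma}, the losses at infinity and on $\Sigma$ amount to $\|\phi\|_1^{O(1)}$. Together with Steps 1 and 2, this gives
\[
\cE\ll_\epsilon\|\phi\|_1^{O(1)}\,q_S^\epsilon\,(\dim\xi)^{1-\nu}\prod_{v\in S}B_v ,
\]
where $B_v$ is the right side of (i), (ii) or (iii) of Proposition \ref{p:large} for $\pi=\sigma_v$. On $S\cap\Sigma$ we have used that $\deg(\sigma_v)^{1-\nu}\lesssim B_v$, which holds because $\deg(\sigma_v)\gtrsim1$ by \eqref{e:degree}. No regularity is needed there, and any fixed finite set may be added to $\Sigma$.

Taking $\epsilon=1/2$ gives part (i) of the theorem. Since $\deg(\sigma_v)\gg q_v^{1/2}$, we have $M\gg q_S^{1/3}$, and parts (ii) and (iii) follow. \qed

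\subsection{Proof of Theorem \ref{t:sharp}}
We isolate one torsion class in \eqref{e:TF} by averaging over twists of $\sigma$.

\emph{The torsion element.} Enlarging the subsystem $\{\alpha:\alpha(\gamma)=1\}$ does not increase the ratio in \eqref{e:nu}. By the Borel--de Siebenthal classification, every maximal proper closed subsystem comes from an element of order $2$ or $3$, except $A_4\times A_4\subset E_8$. That one gives a ratio at least $1-40/114$, which exceeds the ratio $112/240$ given by $E_7\times A_1$ and a regular cocharacter. So the minimum is attained at a pair $(\gamma,\lambda)$ with $\gamma$ of order $2$ or $3$.

As $G$ is split and has a compact maximal torus at infinity, we have $-1\in W$, and there are $r$ strongly orthogonal roots. Embed the norm one torus $U$ of $F(\sqrt{-3})/F$ in each of the corresponding copies of $\mathrm{SL}_2$. This gives a maximal $F$-torus $T\subset G$ on whose character lattice the nontrivial Galois element acts by $-1$. Since $U(F)$ contains the sixth roots of unity, we may take $\gamma\in T(F)$ and $\lambda\in X_*(T)$.

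Let $S_0$ consist of the places above $6$ and the places $u$ with $\gamma\notin K_u$. At $u\in S_0$, torsion elements have bounded order and form finitely many closed conjugacy classes. So there is a compact open subgroup containing $\gamma$ in which every torsion element is $G(F_u)$-conjugate to a power of $\gamma$. Let $K_{S_0}$ be the product of these groups. Let $\xi$ have highest weight $3\sum_{\alpha>0}\alpha$ at each infinite place. Its character there is $\prod_{\alpha>0}\sum_{i=-3}^3\alpha^i$, so $\tr\xi(\gamma)\ne0$.

\emph{The representations.} Choose $v\notin S_0$ inert in $F(\sqrt{-3})$ and of large residue characteristic, and put $S=\{v\}$. Let $G^1$ be the centralizer of $\lambda$. The character $\sum_\alpha\langle\alpha,\lambda\rangle\alpha$ extends to a homomorphism $G^1\to U$. Composing it with a character of $U(k)$ of depth $j\ge2$ gives a $G$-generic character of $G^1(k)$. In the same way $\sum_{\alpha>0}\alpha$ gives a $G^1$-generic character of $T(k)$ of depth $1$.

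For each character $\theta$ of $\mathsf T:=T(k)/T(k)_{0+}$, we obtain a Yu datum with sequence $T\subset G^1\subset G$ and $\rho=\theta$. (The first step is omitted if $G^1=T$.) Let $\sigma_{j,\theta}$ be the resulting regular supercuspidal, and put
\[
f_j:=\frac1{|\mathsf T|}\sum_\theta\theta(\gamma)f_{\sigma_{j,\theta}}=\vol(J)^{-1}\,\overline{\tr\kappa}\;\mathbf 1_{\gamma J^+}.
\]
The elements of $\gamma J^+$ of order prime to $p$ are all $J^+$-conjugate to $\gamma$. By the choice of $(\gamma,\lambda)$ we have $w_\gamma=(1-\nu)w+O(1)$ as $j\to\infty$. So \eqref{e:yu} gives
\begin{equation}\label{e:lower}
|O_\gamma(f_j)|\asymp\deg(\sigma_{j,\theta})^{1-\nu},
\end{equation}
with constants that may now depend on $v$. The formal degree is independent of $\theta$ and tends to infinity.

\emph{Absence of cancellation.} Apply \eqref{e:TF} with $\phi$ the unit element, and average over $\theta$ as above. A contributing class $\gamma'$ is bounded at every place, so it is torsion. Its order is bounded in terms of $G$ and $F$, hence prime to $p$. So $\gamma'$ is $G(k)$-conjugate to $\gamma$, and
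\[
\frac1{|\mathsf T|}\sum_\theta\theta(\gamma)\,|\cF(\xi,\sigma_{j,\theta},K_{S_0})|=\Xi\cdot O_\gamma(f_j),
\]
where $\Xi$ is independent of $j$. By \eqref{e:real}, $\Xi$ is $\pm\tr\xi(\gamma)$ times a finite sum of positive multiples of the signs $(-1)^{q(I_{\gamma',\infty})}$. The class of $\gamma$ itself occurs in this sum.

The groups $I_{\gamma'}$ and $I_\gamma$ are isomorphic at $v$. They are isomorphic at each place of $S_0$, since $\gamma'\neq1$ and $\gamma$ has prime order. Both are unramified at the other finite places. By the product formula for Kottwitz signs \cite{Kot83}, they have the same Kottwitz sign over $F_\infty$. Over $F_\infty$ they also have the same quasi-split inner form, being geometrically isomorphic and having compact maximal tori. Hence $q(I_{\gamma',\infty})\equiv q(I_{\gamma,\infty})\pmod 2$, and $\Xi\neq0$.

Since $\sum_\theta\theta(\gamma)=0$, we may subtract $cM$ from each $|\cF(\xi,\sigma_{j,\theta},K_{S_0})|$ in the average. By \eqref{e:lower}, for every $j$ some $\theta$ satisfies $\bigl||\cF|-cM\bigr|\gg M^{1-\nu}$. \qed

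\end{document}
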